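\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\co}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\kk}{\Bbbk}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mx}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lev}{\mathrm{ev}}
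\newcommand{\rev}{\widetilde{\mathrm{ev}}}
\newcommand{\lcoev}{\mathrm{coev}}
\newcommand{\rcoev}{\widetilde{\mathrm{coev}}}
\newcommand{\labela}{\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}}
\newcommand{\labeli}{\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}}

\begin{document}
\title{On the reduction of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof and Gelaki asked in 2011 whether a fusion category in characteristic zero has good reduction at every prime which does not divide its dimension. We show that it does: every complex fusion category $\cc$ comes from a fusion category over $\oo_E[1/\dim(\cc)]$, where $\oo_E$ is the ring of integers of a number field. No pivotal, braided, or unitary structure is assumed. The proof goes through the center of $\cc$, where the Kirby color turns contractions of $6j$-symbols into link invariants. We also show that tensor functors extend to $p$-adic integral models, whatever the dimensions. It follows that fusion categories of non-zero dimension in characteristic $p$ correspond bijectively to fusion categories over $\overline{\QQ}_p$ whose dimension is a unit, and that a complex semisimple Hopf algebra of dimension $n$ has a Hopf order over some ring $\oo_E[1/n]$.
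\end{abstract}
\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section*{Introduction}
A complex fusion category is described by finitely many numbers, the coefficients of its associativity constraint, and these can be taken algebraic \cite{ENO}. The category has \emph{good reduction} at a prime if, in suitable bases, the constraint and its inverse are integral at that prime. Clearing denominators shows that almost all primes are good, but says nothing about the exceptions. Etingof and Gelaki \cite{EG2} determined the good primes of group-theoretical categories, studied those of quantum group categories, and asked whether a prime which does not divide the dimension of a fusion category is always good. To our knowledge, this was known only for families admitting an explicit construction. A recent instance is that of certain Haagerup--Izumi categories \cite[Proposition 8.8]{GSY}.

The opposite passage is well understood. Etingof, Nikshych, and Ostrik \cite{ENO} lifted every fusion category of non-zero dimension from characteristic $p$ to characteristic zero, following the case of Hopf algebras \cite{EG1}. Etingof \cite{Et} proved that inequivalent categories have inequivalent lifts, and that certain classes of tensor functors between lifts can be reduced modulo $p$. The question of Etingof and Gelaki amounts to asking whether every category with an admissible dimension is a lift.

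We answer it in full. Denoting by $\oo_E$ the ring of integers of a number field $E$, our results are the following:
\begin{enumerate}
\labeli
\item Every complex fusion category $\cc$ has a model over some ring $\oo_E[1/\dim(\cc)]$.
\item If two fusion categories over $\overline{\QQ}_p$ have models over $\overline{\ZZ}_p$, then every tensor functor between them extends to the models.
\item Lifting is a bijection from the fusion categories of non-zero dimension over $\overline{\mathbb{F}}_p$ to the fusion categories over $\overline{\QQ}_p$ whose dimension is a unit.
\item Every complex semisimple Hopf algebra of dimension $n$ has a Hopf order over some ring $\oo_E[1/n]$.
\end{enumerate}

We use the framework of Brugui\`eres and Virelizier \cite{BV} for fusion categories over a commutative ring. They study the center through the integral and the pairing of its coend, by means of a handleslide property. They find that, for a pivotal category, the center is modular over any ring, and that its semisimplicity depends only on the invertibility of the dimension. We too pass through the center, to construct the category over the ring. The integral of the coend of $\zz(\cc)$ is the Kirby color. Since $\zz(\cc)$ is non-degenerate, a circle with this color projects onto the unit object, and the only denominator in this projector is $\dim(\cc)^2$. So, away from $\dim(\cc)$, each contraction of $6j$-symbols of $\zz(\cc)$ is an integral combination of link invariants. We bound link invariants with harmonic maps to buildings, using an analogue of the handleslide property in the Grothendieck ring. An estimate for the denominators of Haar integrals then gives a model of $\zz(\cc)$, and a maximal order in an algebra of $\zz(\cc)$ gives a model of $\cc$.

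Several ingredients are borrowed. Trading sums of $6j$-symbols for links is the principle of the chain-mail of Roberts \cite{Ro}. Harmonic maps to buildings are due to Gromov and Schoen \cite{GS}. The associated differentials appear in \cite{Ka,Ey}, and Klingler \cite{Kl} used their vanishing to bound representations. Non-abelian Hodge theory was brought to braided fusion categories, at the archimedean place, by Godfard \cite{Go1,Go2}. For quantum groups, integrality of link invariants and of braid group representations is known by explicit methods, see \cite{MW,GM}. Invariant theory was applied to fusion categories and Hopf algebras in \cite{HT,Me,Et}. Our treatment of maximal orders imitates the reduced fiber theorem of rigid geometry, and relies on a theorem of Coulembier, Stroi\'nski, and Zorman \cite{CSZ}.

\subsection*{Organization of the text}
Section~\ref{sec-prelim} fixes the language of fusion categories over rings and of their models. The main results are stated in Section~\ref{sec-main}. Section~\ref{sec-tools}, in which no category appears, gives two boundedness criteria, one for local systems and one for tensors. We apply them in Section~\ref{sec-proofs} to prove the main results.

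\section{Fusion categories and their models}\label{sec-prelim}

Throughout, $p$ is a prime number and $K=\overline{\QQ}_p$, with its absolute value normalized by $|p|=1/p$. We denote by $\oo$ the valuation ring of $K$, by $\mx$ its maximal ideal, and by $k=\overline{\mathbb{F}}_p$ its residue field. A \emph{local field} is a finite extension $E$ of $\QQ_p$ inside $K$, and then $\oo_E=\oo\cap E$. Our general reference on tensor categories is \cite{EGNO}.

\subsection{Fusion categories over a ring}
Let $\kk$ be a commutative ring. Following \cite{BV}, an object of a $\kk$-linear additive category is \emph{scalar} if its endomorphism ring is $\kk$. We call the category \emph{split} if it has a finite set $I$ of scalar objects, with no non-zero morphism between distinct ones, such that every object is a finite direct sum of elements of $I$. A \emph{fusion category} over $\kk$ is a split rigid $\kk$-linear monoidal category with $\un\in I$. A \emph{tensor functor} is a $\kk$-linear strong monoidal functor.

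Given a ring morphism $\kk\to\kk'$, extending the scalars in the Hom modules of a fusion category $\cc$ over $\kk$ yields a fusion category $\cc_{\kk'}$ over $\kk'$. When $\kk\subset\kk'$, we say that $\cc$ is a \emph{model} over $\kk$ of any fusion category equivalent to $\cc_{\kk'}$. Braided models are defined likewise. A fusion category over $K$ has \emph{good reduction} if it has a model over~$\oo$.

\subsection{Dimensions}\label{sec-dim}
Let $\cc$ be a fusion category over an algebraically closed field. Each $a\in I$ has a non-zero squared norm $\|a\|^2$, and $\dim(\cc)=\sum_{a\in I}\|a\|^2$.

In characteristic zero, $\cc$ has a \emph{sphericalization} $\widetilde\cc$, see \cite[Section 7.21]{EGNO}. This is a spherical fusion category with a tensor functor to $\cc$. Its simple objects are the lifts of those of $\cc$. Each $a\in I$ has two lifts, which differ by the sign of the pivotal isomorphism, and whose dimensions are the two square roots of $\|a\|^2$. These dimensions are algebraic integers, being values of a character of the Grothendieck ring. If $\cc$ is braided, then $\widetilde\cc$ is ribbon and the functor $\widetilde\cc\to\cc$ is braided.

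\subsection{Coordinates}\label{sec-coord}
The \emph{multiplicity modules} of a fusion category over $\kk$ are the free modules $M_{ab}^c=\Hom(c,a\otimes b)$, for $a,b,c\in I$. The associativity constraint, and the braiding if there is one, amount to isomorphisms
$$
F_{abc}^d\co\bigoplus_{e\in I}M_{ab}^e\otimes M_{ec}^d\to\bigoplus_{f\in I}M_{bc}^f\otimes M_{af}^d
\qquad\text{and}\qquad R_{ab}^c\co M_{ab}^c\to M_{ba}^c .
$$
The components of $F_{aa^*a}^a$ and of its inverse indexed by $e=f=\un$ are maps, in opposite directions, between two modules of rank one. Their product $\xi_a\in\kk$ is independent of any choice of bases. Over a field, $\xi_a^{-1}=\|a\|^2$ by the definition of the squared norm.

Conversely, take free $\kk$-modules $M_{ab}^c$ whose ranks are the fusion rules of some fusion category, and isomorphisms $F$ satisfying the pentagon equations. They define a split monoidal category. Indeed $\un\otimes\un\cong\un$, and tensoring with $\un$ on either side is an equivalence, so $\un$ is a unit object \cite[Section 2.1]{EGNO}. This category is rigid if and only if all the $\xi_a$ are invertible. To see this, take generators of $\Hom(\un,a\otimes a^*)$ and $\Hom(a^*\otimes a,\un)$. Up to units, their two zigzag composites are one of the two factors of $\xi_a$ and one of the two factors of $\xi_{a^*}$. If both are invertible, rescale so that the first is the identity. The second is then an invertible idempotent, so it is the identity too.

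In particular $\dim(\cc)=\sum_a\xi_a^{-1}$ makes sense over any ring, and commutes with extension of scalars.

\begin{lem}\label{lem-coord}
Let $\cc$ be a fusion category over an algebraically closed field of characteristic zero, and let $\kk$ be a subring which is integrally closed in its fraction field. If the multiplicity spaces have bases in which $F^{\pm1}$ have entries in $\kk$, then $\cc$ has a model over $\kk$. If moreover $\cc$ is braided and $R^{\pm1}$ have entries in $\kk$, then this model is braided.
\end{lem}
\begin{proof}
We have $\xi_a\in\kk$, and $\xi_a^{-1}=\|a\|^2$ is an algebraic integer. So $\xi_a\in\kk^\times$.
\end{proof}

\subsection{The center}\label{sec-center}
A braided fusion category over an algebraically closed field is \emph{non-degenerate} if $\un$ is its only simple object which is transparent, that is, has trivial double braiding with every object. Let $\cc$ be a fusion category over $K$. We use two facts about its center.
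\begin{enumerate}
\labela
\item The category $\zz(\cc)$ is a non-degenerate braided fusion category of dimension $\dim(\cc)^2$. See \cite{Mu1} for the spherical case, \cite{BV} for the pivotal case, and \cite[Theorem 2.15]{ENO}, \cite[Section 8.20]{EGNO} in general.
\item The right adjoint of the forgetful functor sends $\un$ to a commutative algebra $A$ in $\zz(\cc)$ with $\Hom(\un,A)=K$, and the monoidal category of right $A$-modules in $\zz(\cc)$ is equivalent to $\cc$. See \cite[Proposition 6.1]{BN} and \cite[Lemma 3.5]{DMNO}.
\end{enumerate}

\section{Main results}\label{sec-main}
The proofs of the statements below are given in Section~\ref{sec-proofs}.

\begin{thm}\label{thm-main}
Let $\cc$ be a fusion category over $K$ such that $\dim(\cc)\in\oo^\times$. Then $\cc$ has a model over $\oo$. If $\cc$ is braided, then it has a braided model over $\oo$.
\end{thm}

The second theorem has no hypothesis on the dimensions.

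\begin{thm}\label{thm-functors}
Let $\cc$ and $\dd$ be fusion categories over $\oo$. Every tensor functor $\cc_K\to\dd_K$ is isomorphic to the extension of a tensor functor $\cc\to\dd$. In particular, a fusion category over $K$ has at most one model over $\oo$, up to equivalence.
\end{thm}

Applying Theorem~\ref{thm-main} at all primes gives a global statement.

\begin{cor}\label{cor-global}
Every (braided) fusion category $\cc$ over $\CC$ has a (braided) model over $\oo_E[1/\dim(\cc)]$, for some number field $E\subset\CC$.
\end{cor}

By Theorem~\ref{thm-functors}, a fusion category over $K$ with good reduction has a well-defined \emph{reduction}, which is a fusion category over $k$.

\begin{cor}\label{cor-lift}
\begin{enumerate}
\labela
\item Reduction is a bijection from the equivalence classes of fusion categories over $K$ with dimension in $\oo^\times$ to the equivalence classes of fusion categories over $k$ with non-zero dimension. Its inverse is the lifting of \cite{ENO}.
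\item A fusion category over $K$ with dimension in $\oo^\times$ is equivalent to each of its conjugates under the inertia subgroup of $\mathrm{Gal}(K/\QQ_p)$.
\end{enumerate}
\end{cor}

Assertion (b) means that the field of moduli of a complex fusion category is unramified over $\QQ$ at the primes which do not divide the dimension.

\begin{cor}\label{cor-hopf}
Let $n$ be a positive integer.
\begin{enumerate}
\labela
\item Every semisimple Hopf algebra of dimension $n$ over $\CC$ is obtained by extension of scalars from a Hopf algebra which is free of rank $n$ over $\oo_E[1/n]$, for some number field $E$.
\item If $p\nmid n$, then the lifting of \cite{EG1} is a bijection from the isomorphism classes of semisimple and cosemisimple Hopf algebras of dimension $n$ over $k$ to those of semisimple Hopf algebras of dimension $n$ over $K$.
\end{enumerate}
\end{cor}

Denominators cannot be avoided in Assertion (a): Cuadra and Meir \cite{CM} found semisimple Hopf algebras with no Hopf order over any ring $\oo_E$.

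\begin{exa}
A Tambara--Yamagami category for the group $\ZZ/p\ZZ$ has dimension $2p$ and a simple object of squared norm $p$. By Section~\ref{sec-coord}, it has no model over $\oo$. So the hypothesis of Theorem~\ref{thm-main} cannot be dropped. It is not a necessary condition either: the category of vector spaces graded by a finite group has a model over $\ZZ$. We do not determine which divisors of the dimension are bad primes.
\end{exa}

\section{Bounded local systems and bounded tensors}\label{sec-tools}

In Sections~\ref{sec-harm} and~\ref{sec-diff}, we attach symmetric differentials to a $p$-adic local system, whose vanishing forces boundedness. This construction is known \cite{Ka,Ey}, and we derive the properties we need from the basic theorems on harmonic maps. In Section~\ref{sec-tensors}, we show that a family of tensors with integral contractions has an integral point in its orbit closure. In Sections~\ref{sec-harm}, \ref{sec-diff}, and~\ref{sec-links}, varieties are complex, smooth, connected, and quasi-projective.

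\subsection{Harmonic maps}\label{sec-harm}
Let $E$ be a local field, $\Gamma=\log|E^\times|$, and $\Delta$ be the space of ultrametric norms on $E^N$, that is, the extended Bruhat--Tits building of $\GL_N(E)$. A basis $(e_i)$ of $E^N$ defines an \emph{apartment}, made of the norms $\sum x_ie_i\mapsto\max|x_i|\exp(-u_i)$, which the coordinates $u_i$ identify with the Euclidean space $\RR^N$. The closed chambers form a locally finite cover of $\Delta$, and any two lie in a common apartment. On the intersection of two apartments, the coordinates differ by a permutation and a translation in $\Gamma^N$. So the multiset $\{u_i \bmod\Gamma\}$ is a continuous $\GL_N(E)$-invariant function on $\Delta$.

Let $X$ be a projective variety with a K\"ahler metric, $\widetilde X$ its universal cover, and $\rho\co\pi_1(X)\to\GL_N(E)$ a representation. We use the following results on $\rho$-equivariant harmonic maps $u\co\widetilde X\to\Delta$.
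\begin{itemize}
\item[(H1)] Such a map is locally Lipschitz. Outside a closed set of Hausdorff codimension at least two it is \emph{regular}, meaning that it takes its values locally in an apartment, and there its coordinates $u_i$ are pluriharmonic \cite[Theorems 2.4, 6.4, 7.3]{GS}.
\item[(H2)] The squared distance between two such maps is subharmonic \cite[Section 5]{GS}.
\item[(H3)] Assume $\rho$ is semisimple. After enlarging $E$ and replacing $X$ by a finite \'etale cover, there is such a map whose pullback by any morphism of projective varieties $X_1\to X$ is harmonic. See \cite{Ey}, \cite[Theorem A]{BDDM}, and \cite{DM}.
\end{itemize}
The references state (H3) for the building of the Zariski closure of the image of $\rho$. After the two replacements this group is connected, reductive, and split, and its extended building embeds equivariantly in $\Delta$ as a closed convex subset \cite{La}. A harmonic map to a closed convex subset is harmonic as a map to $\Delta$, because the projection onto the subset does not increase distances.

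\begin{lem}\label{lem-harm}
Let $u$ be a $\rho$-equivariant harmonic map and $j\geq1$.
\begin{enumerate}
\labela
\item The expression $\sum_i(\partial u_i)^j$, defined at the regular points, extends to a section $s_j(u)\in H^0(X,\Sym^j\Omega_X^1)$.
\item The section $s_j(u)$ depends only on $\rho$.
\item If $f\co X_1\to X$ is a morphism of projective varieties and $f^*u$ is harmonic, then $s_j(f^*u)=f^*s_j(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
The expression in (a) does not depend on the apartment. By (H1), it is holomorphic and bounded outside a closed set of Hausdorff codimension at least two. Such a set is removable for bounded holomorphic functions, whence (a).

Let $v$ be another $\rho$-equivariant harmonic map. By (H2) and compactness, the distance from $u$ to $v$ is constant. The sets $u^{-1}(\sigma)\cap v^{-1}(\sigma')$, for closed chambers $\sigma$ and $\sigma'$, form a locally finite closed cover of $\widetilde X$, so the union of their interiors is dense. On each interior, $u$ and $v$ are harmonic maps to one apartment $\RR^N$. The Laplacian of the constant function $\|u-v\|^2$ is $2\|du-dv\|^2$, so $du=dv$ there. This proves (b).

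In (c), the image of $f$ might contain no regular point, so we first describe $u$ everywhere. The polynomial $\prod_i(t-\partial u_i)$ has algebraic symmetric differentials as coefficients, by (a), and is a product of linear factors at every point of $X$. Hence there is a generically finite surjection $Z\to X$ of projective varieties on which it becomes $\prod_i(t-\alpha_i)$, for rational $1$-forms $\alpha_i$. These are locally bounded, hence regular. Set $h_i=2\,\mathrm{Re}\int\alpha_i$ on $\widetilde Z$. The points of $\widetilde Z$ which lie over regular points and at which $Z\to X$ is \'etale form a dense open set. It is connected, as its complement has codimension at least two. Near each of its points, the $u_i$ differ from the $h_i$ by constants, up to order. Now two finite families of real analytic germs with values in $\RR/\Gamma$ coincide up to order as soon as they have the same multiset of values at each point. By analytic continuation and then by continuity, there are constants $c_i$ such that
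\begin{equation}\label{eq-multiset}
\{u_i\bmod\Gamma\}=\{c_i+h_i\bmod\Gamma\}\quad\text{on the whole of }\widetilde Z.
\end{equation}
Choose a generically finite surjection $Z_1\to X_1$ of projective varieties such that $Z_1\to X$ factors through $Z$. Pulling \eqref{eq-multiset} back to $\widetilde Z_1$ and differentiating over the regular points of $f^*u$, we obtain (c).
\end{proof}

\subsection{The differentials of a local system}\label{sec-diff}
Let $V$ be a local system of finite dimensional $K$-vector spaces on a variety $Y$. We call $V$ \emph{admissible} if its pullback to some finite \'etale cover $Y'$ extends to a local system on a smooth projective compactification $X$ of $Y'$. It then extends to every such compactification, by birational invariance of $\pi_1(X)$. Direct sums and pullbacks of admissible local systems are admissible.

\begin{lem}\label{lem-adm}
Let $Y_0$ be the complement of a normal crossing divisor in a projective variety $\overline Y_0$, and let $V_0$ be a local system on $Y_0$ whose monodromy around each component of the divisor has finite order. If the restriction of $V$ to a dense Zariski open subset of $Y$ is a pullback of $V_0$, then $V$ is admissible.
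\end{lem}
\begin{proof}
By Selberg's lemma, the monodromy group of $V$ is torsion free on some finite \'etale cover $Y'$. Let $X$ be a smooth projective compactification of $Y'$. The rational map from $X$ to $\overline Y_0$ is defined at a general point of each boundary divisor. So a small loop around this divisor is sent to $Y_0\cap U$, with $U$ a small polydisc in $\overline Y_0$. The group $\pi_1(Y_0\cap U)$ is abelian and generated by elements acting with finite order. The monodromy of the loop thus has finite order, and so is trivial.
\end{proof}

\begin{prop}\label{prop-diff}
To each isomorphism class of admissible local systems $V$ of rank $N$ on $Y$ are attached algebraic sections $s_j(V)$ of $\Sym^j\Omega_Y^1$, for $j\geq1$, such that:
\begin{enumerate}
\labela
\item $s_j(V\oplus V')=s_j(V)+s_j(V')$, and $s_j(f^*V)=f^*s_j(V)$ for every morphism $f$.
\item For each tangent vector $\eta$, there are $\lambda_1,\dots,\lambda_N\in\CC$ such that $s_j(V)(\eta)=\sum_i\lambda_i^j$ for all $j$.
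\item If $Y$ is the complement of a smooth divisor $D$ in a variety, then $s_j(V)$ extends to a section of $\Sym^j(\Omega^1(\log D))$.
\item If all the $s_j(V)$ vanish, then the semisimplification of $V$ has a bounded monodromy group.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $Y'\subset X$ as above, with $Y'\to Y$ Galois, such that the semisimplification of the extended local system is defined over a local field $E$ and has a harmonic map $u$ as in (H3). Enlarging $E$ embeds $\Delta$ as a closed convex subset of a larger building, compatibly with the coordinates, and so does not change $s_j(u)$. On projective varieties, pullbacks of semisimple local systems in characteristic zero are semisimple \cite[Theorem 1]{Si}. Any two choices of $(Y',X)$ are dominated by a third. Lemma~\ref{lem-harm} therefore shows that the $s_j(u)$ are compatible with all changes of choices, including deck transformations. So they descend to sections $s_j(V)$ on $Y$, and these commute with pullbacks for the same reason.

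The direct sum of norms embeds a product of two buildings as a closed convex subset of a third, which gives additivity. Assertion (b) holds at regular points, and elsewhere by passing to the limit, the $\partial u_i$ being locally bounded.

For (c), let $y_1=0$ be a local equation of $D$. The normalization of $Y\cup D$ in $Y'$ is smooth, with local coordinates $t_1=y_1^{1/e}$ and $t_i=y_i$ for $i>1$. We may choose $X$ to contain it. Since $dt_1=(t_1/e)\,dy_1/y_1$, the coefficients of $s_j(V)$ in the frame $(dy_1/y_1,dy_2,\dots)$ are bounded, hence regular.

If all the $s_j(V)$ vanish, then $du=0$ almost everywhere. So $u$ is constant, and its value is an invariant norm. The semisimplification of $V$ stays semisimple on $Y'$, so its monodromy group has a bounded subgroup of finite index. This proves (d).
\end{proof}

\subsection{Tensors with integral contractions}\label{sec-tensors}
We begin with an estimate based on the classical factorization of a random unitary matrix into plane rotations, which goes back to Hurwitz.

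\begin{lem}\label{lem-haar}
The Haar integral over $\mathrm{U}(n)$ of a monomial of degree at most $m$ in the matrix entries and their conjugates is a rational number, whose $p$-adic absolute value is at most $(m+n)^{n^2}$.
\end{lem}
\begin{proof}
Consider independent random matrices $g_0,\dots,g_{n-1}$ as follows. The matrix $g_0$ multiplies the first coordinate by a uniform phase. For $i\geq1$, the matrix $g_i$ acts on the coordinates $i,i+1$ by $\left(\begin{smallmatrix}\bar a&b\\-\bar b&a\end{smallmatrix}\right)$, where $a$ and $b$ have independent uniform phases and $x=|b|^2=1-|a|^2$ has density $ix^{i-1}$ on $[0,1]$. By induction on $n$, the last column of $g_0\cdots g_{n-1}$ is uniform on the unit sphere. So multiplying on the right by an independent Haar matrix of $\mathrm{U}(n-1)$ gives a Haar matrix of $\mathrm{U}(n)$.

Iterating, a Haar matrix is a product of independent phases and of $n(n-1)/2$ independent rotations. Expand the monomial and integrate the phases. The result is an integer combination of products of at most $n^2$ numbers of the form $i\int_0^1x^{r+i-1}(1-x)^s\,dx$, with $r+s\leq m$ and $i\leq n$. Each of these is an integer combination of fractions $1/l$ with $l\leq m+n$, and $1/l$ has $p$-adic absolute value at most $l$.
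\end{proof}

Let $(M_i)$ be a finite family of finite dimensional $K$-vector spaces with bases, and set $G=\prod_i\GL(M_i)$. Let $W=\bigoplus_\lambda W_\lambda$ be a finite sum, where each $W_\lambda$ is the space of linear maps between two tensor products of spaces $M_i$. Let $T=(T_\lambda)\in W$. A \emph{contraction} of $T$ is a scalar
$$
\mathrm{Tr}\bigl(P\circ(T_{\lambda_1}\otimes\cdots\otimes T_{\lambda_m})\bigr),
$$
where $P$ is a permutation of tensor factors which matches each factor $M_i$ of the target with a factor of the source having the same index $i$.

\begin{prop}\label{prop-tensors}
If all the contractions of $T$ lie in $\oo$, then the Zariski closure of the orbit $G\cdot T$ contains a point with coordinates in $\oo$.
\end{prop}
\begin{proof}
Let $E$ be a local field containing the coordinates of $T$, with uniformizer $\pi$. The orbit closure is defined over $E$. Let $B$ be the quotient of the polynomial ring $\oo_E[W]$ by the ideal of polynomials vanishing on the orbit. It is torsion free. If $\pi$ is not invertible in $B$, then the $\pi$-adic completion $\widehat B$ is non-zero and torsion free, and $\widehat B[1/\pi]$ is a non-zero affinoid algebra. Any of its maximal ideals gives a morphism $B\to\oo$, see \cite[Chapter 6]{BGR}, and this is the required point.

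Suppose then that some $h\in\oo_E[W]$ equals $\pi^{-1}$ on the orbit. Denote by $\int dg$ the invariant linear form on the regular functions on $G$ which sends $1$ to $1$. It is defined over $\QQ$, and over $\CC$ it is the Haar integral on a product of unitary groups. For $j\geq1$,
$$
\pi^{-j}=\int h(gT)^j\,dg .
$$
The right-hand side is an $\oo_E$-linear combination of scalars $\bar\varphi(T_{\lambda_1}\otimes\cdots\otimes T_{\lambda_m})$. Here $m\leq j\deg h$, the form $\varphi$ is a coordinate on $W_{\lambda_1}\otimes\cdots\otimes W_{\lambda_m}$, and $\bar\varphi=\int\varphi\circ g\,dg$. The coordinates of $\bar\varphi$ are integrals of monomials of degree $O(j)$ in the entries of $g$ and $g^{-1}$. By Lemma~\ref{lem-haar}, they are rational numbers of $p$-adic absolute value at most $Cj^C$, with $C$ independent of $j$.

The form $\bar\varphi$ is $G$-invariant. By the first fundamental theorem of invariant theory over $\ZZ$ \cite[Section 4]{DP}, an invariant linear form with integer coordinates on a mixed tensor power is an integer combination of complete contractions. So $\bar\varphi$ is a combination of complete contractions with coefficients of absolute value at most $Cj^C$. The hypothesis and the ultrametric inequality give $|\pi|^{-j}\leq Cj^C$ for all $j$, which is absurd.
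\end{proof}

\section{Proofs}\label{sec-proofs}
We bound link invariants in Section~\ref{sec-links}, and deduce in Section~\ref{sec-nondeg} that non-degenerate braided categories of invertible dimension have good reduction. Section~\ref{sec-orders} treats orders in algebras. The two theorems are proved in Sections~\ref{sec-proof-main} and~\ref{sec-proof-functors}, and their corollaries in Section~\ref{sec-proof-cor}.

\subsection{Link invariants}\label{sec-links}
Let $\bb$ be a ribbon fusion category over $K$. By Vafa's theorem \cite[Section 8.18]{EGNO}, its twist satisfies $\theta^r=\id$ for some $r\geq1$. Let $\delta(a)>0$ be the Frobenius--Perron dimension of $a\in I$, and set $\mu=\sum_a\delta(a)^2$. In the real Grothendieck ring, an analogue of the handleslide property takes the form $[b]\cdot\sum_a\delta(a)[a]=\delta(b)\sum_a\delta(a)[a]$. Hence
\begin{equation}\label{eq-slide}
\sum_{a,b\in I}\delta(a)\delta(b)\,[a\otimes b]=\mu\sum_{e\in I}\delta(e)\,[e].
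\end{equation}

Fix $x,c\in I$. Given objects $X_1,\dots,X_n$, the braiding defines a local system with fiber $\Hom(c,X_1\otimes\cdots\otimes X_n)$ on the space of configurations of $n$ distinct points of $\CC$ colored by these objects. Up to isomorphism, it is additive in each color and independent of the numbering of the points. Let $S\subset\CC$ be a non-empty finite set, colored by a family of objects $a=(a_s)_{s\in S}$. Keeping $S$ fixed and moving one more point $z$, colored by $x$, we get a local system $V_{S,a}$ on $\CC\setminus S$. Its local monodromies are conjugate to double braidings $\theta_{x\otimes X}(\theta_x^{-1}\otimes\theta_X^{-1})$ or their inverses, so it is admissible. Fix $j\geq1$ and define rational functions of $z$ by
$$
s_j(V_{S,a})=f_{S,a}(z)\,dz^j,\qquad
f_S=\mu^{-\#S}\sum_{a\in I^S}\Bigl(\prod_{s\in S}\delta(a_s)\Bigr)f_{S,a}.
$$

\begin{lem}\label{lem-collide}
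Let $z\in\CC\setminus S$. There is a polynomial $Q$ of degree at most $j$ such that
$$
\frac{Q(w)}{(w-z)^j}=
\begin{cases}f_{S\cup\{w\}}(z)&\text{if }w\notin S\cup\{z\},\\ f_S(z)&\text{if }w\in S.\end{cases}
$$
\end{lem}
\begin{proof}
Set $Y=\{(z,w)\in(\CC\setminus S)^2\mid z\neq w\}$. For $a\in I^S$ and $b\in I$, coloring $w$ by $b$ gives a local system $V_{a,b}$ on $Y$. Compactify $Y$ by blowing up $\PP^1\times\PP^1$ at the points $(s,s)$, for $s\in S\cup\{\infty\}$. The boundary has normal crossings. Along each of its components, either two or three points collide, or one or two points go to infinity. The corresponding monodromy is conjugate to a product of operators $\theta^{\pm1}$ applied to nested or disjoint blocks of tensor factors. These operators commute, so the order of the monodromy divides $r$. By Lemma~\ref{lem-adm}, $V_{a,b}$ is admissible.

Let $g_{a,b}=s_j(V_{a,b})(\partial/\partial z)$, a regular function on $Y$. By Proposition~\ref{prop-diff}(a), we have $g_{a,b}(z,w)=f_{S\cup\{w\},(a,b)}(z)$. The complement of $Y$ in $(\CC\setminus S)\times\PP^1$ is the disjoint union of the diagonal and of the divisors $w=s$, for $s\in S\cup\{\infty\}$. The field $\partial/\partial z$ is tangent to the latter, and $(w-z)\partial/\partial z$ vanishes on the diagonal. By Proposition~\ref{prop-diff}(c), the only pole of $g_{a,b}$ is the diagonal, and its order is at most $j$. So $(w-z)^jg_{a,b}$ is a polynomial of degree at most $j$ in $w$.

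Let us compute $g_{a,b}(z,s)$ for $s\in S$. Consider the smooth surface
$$
Y^+=\Bigl\{(z,w,t)\in\CC^3\;\Big|\; z\notin S,\ z\neq w,\ t^r=\prod_{s'\in S}(w-s')\Bigr\}.
$$
The pullback of $V_{a,b}$ to the open set $t\neq0$ has trivial monodromy around $t=0$. So it extends to a local system $V^+$ on $Y^+$, which is admissible by Lemma~\ref{lem-adm}. A finite set of loops generating $\pi_1(\CC\setminus S)$ avoids a small disc around $s$. When $w$ lies in this disc and $z$ follows these loops, the strands of $s$ and $w$ behave as one cable. Thus the restriction of $V^+$ to the curve $w=s$ is isomorphic to $V_{S,a'}$, where $a'$ is obtained from $a$ by replacing $a_s$ with $a_s\otimes b$. Proposition~\ref{prop-diff}(a), applied to this curve and to the open set $t\neq0$, gives $g_{a,b}(z,s)=f_{S,a'}(z)$.

Now sum the $g_{a,b}$ with the weights $\mu^{-\#S-1}\delta(b)\prod_{s'}\delta(a_{s'})$. The sum is $f_{S\cup\{w\}}(z)$ on $Y$. At $w=s$ it is $f_S(z)$, by additivity of $s_j$ and \eqref{eq-slide}.
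\end{proof}

\begin{lem}\label{lem-vanish}
For all $S$ and all $a\in I^S$, the semisimplification of $V_{S,a}$ has a bounded monodromy group.
\end{lem}
\begin{proof}
Assume first that $\#S>j$. The polynomial $Q(w)-f_S(z)(w-z)^j$ then has more than $j$ roots, and so $f_{S\cup\{w\}}=f_S$ for every $w$. Consequently $f_S=f_{S\cup S'}=f_{S'}$ whenever $\#S'>j$. Taking $S'$ disjoint from $S$, we see that $f_S$ has no pole in $\CC$. By Proposition~\ref{prop-diff}(c), it is $O(z^{-j})$ at infinity. Hence $f_S=0$. By Lemma~\ref{lem-collide} and descending induction on $\#S$, this holds for every $S$.

Fix $S$ and $z$, and let $j$ vary. By Proposition~\ref{prop-diff}(b), we have $f_{S,a}(z)=\sum_i\lambda_{a,i}^j$ for complex numbers $\lambda_{a,i}$ independent of $j$. So a fixed combination of the $\lambda_{a,i}^j$ with positive coefficients vanishes for all $j\geq1$. Grouping equal values and using a Vandermonde determinant, we find that all the $\lambda_{a,i}$ are zero. We conclude by Proposition~\ref{prop-diff}(d).
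\end{proof}

\begin{lem}\label{lem-links}
The invariant of any framed oriented link in $\RR^3$ colored by simple objects of $\bb$ lies in $\oo$.
\end{lem}
\begin{proof}
Let $a_1,\dots,a_n,c\in I$, and let $U$ be the semisimplification of the representation of the pure braid group $P_n$ on $\Hom(c,a_1\otimes\cdots\otimes a_n)$. The braids in which only the $i$-th point moves form a normal subgroup $N_i$, and $P_n=N_1\cdots N_n$. By Clifford's theorem, $U$ is semisimple over $N_i$. So $N_i$ has bounded image in $\End(U)$, by Lemma~\ref{lem-vanish} with $x=a_i$. Therefore $P_n$ has bounded image, and the eigenvalues of its elements lie in $\oo$. The same is true of any braid $\beta$ preserving the colors, since a power of $\beta$ is pure.

Every link is the closure of such a braid $\beta$. Up to a root of unity accounting for the framing, its invariant is $\sum_{c}\dim(c)\,\mathrm{Tr}\bigl(\beta\mid\Hom(c,a_1\otimes\cdots\otimes a_n)\bigr)$, which lies in~$\oo$.
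\end{proof}

\subsection{Non-degenerate braided categories}\label{sec-nondeg}
In this section, $\bb$ is a non-degenerate braided fusion category over $K$, with braiding $\tau$, such that $\dim(\bb)\in\oo^\times$.

Choose for each $a\in I$ a lift to the ribbon category $\widetilde\bb$, and let $d_a\in\oo$ be its dimension. This equips $a$ with left and right duality morphisms $\lev_a,\lcoev_a,\rev_a,\rcoev_a$ in $\bb$. A \emph{word} is a tensor product of objects $a$ and $a^*$ with $a\in I$. A framed tangle colored by $I$ defines a morphism between words in $\widetilde\bb$, hence in $\bb$. We call a morphism of $\bb$ between words \emph{integral} if it is an $\oo$-linear combination of such morphisms. Integral morphisms are stable under composition and tensor product. By Lemma~\ref{lem-links} applied to $\widetilde\bb$,
\begin{equation}\label{eq-closed}
\text{every integral endomorphism of the empty word lies in }\oo.
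\end{equation}
For a word $w$, set $H(w)=\Hom_\bb(\un,w)$. Composition identifies its dual with $\Hom_\bb(w,\un)$. If $(v_\alpha)$ and $(\varphi_\alpha)$ are dual bases, then $\Pi_w=\sum_\alpha v_\alpha\varphi_\alpha$ is the projector of $w$ onto its $\un$-isotypical component.

\begin{lem}\label{lem-kirby}
The projectors $\Pi_w$ are integral, and $d_a\in\oo^\times$ for all $a\in I$.
\end{lem}
\begin{proof}
In the ribbon fusion category $\widetilde\bb$, a circle carrying the Kirby color $\sum_b\dim(b)\,b$ and surrounding a simple object acts on it by $\dim(\widetilde\bb)=2\dim(\bb)$ if the object is transparent, and by zero otherwise. This is the usual consequence of the handleslide property \cite[Lemma 2.13]{Mu2}. As $\bb$ is non-degenerate, the transparent simple objects of $\widetilde\bb$ are the two lifts of $\un$. The two lifts of an object $a$ contribute equally to the circle, because changing the lift changes the sign of both the dimension and the loop. Thus
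$$
\Pi_w=\frac1{\dim(\bb)}\sum_{a\in I}d_a\cdot(\text{a circle colored by $a$ around }\id_w),
$$
which is integral.

We have $\Pi_{a\otimes a^*}=d_a^{-1}\lcoev_a\rev_a$ and $\Pi_{a^*\otimes a}=d_a^{-1}\rcoev_a\lev_a$. So the closure of the integral morphism $(\Pi_{a\otimes a^*}\otimes\id_a)(\id_a\otimes\Pi_{a^*\otimes a})$ is $d_a^{-2}$ times a single loop, that is, $d_a^{-1}$. It lies in $\oo$ by \eqref{eq-closed}.
\end{proof}

Given words $w_i$ and $w_i'$, a morphism $t\co w_1\otimes\cdots\otimes w_m\to w'_1\otimes\cdots\otimes w'_n$ defines a linear map
$$
\langle t\rangle\co H(w_1)\otimes\cdots\otimes H(w_m)\to H(w'_1)\otimes\cdots\otimes H(w'_n),
$$
whose matrix coefficients are the scalars $(\varphi_1\otimes\cdots\otimes\varphi_n)\,t\,(v_1\otimes\cdots\otimes v_m)$. We identify $M_{ab}^c$ with $H(a\otimes b\otimes c^*)$ by $v\mapsto\hat v=(v\otimes\id_{c^*})\lcoev_c$. Let $T$ be the family of the components of $F^{\pm1}$ and $R^{\pm1}$, viewed as tensors on the spaces $M_{ab}^c$.

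\begin{lem}\label{lem-contr}
All the contractions of $T$ lie in $\oo$.
\end{lem}
\begin{proof}
We first show that each member of $T$ is of the form $\langle t\rangle$ with $t$ integral. For $v\in M_{ab}^c$ we have $v=(\id\otimes\lev_c)(\hat v\otimes\id_c)$. For $\varphi\co a\otimes b\otimes c^*\to\un$, set
$$
\check\varphi=d_c\,(\varphi\otimes\id_c)(\id_{a\otimes b}\otimes\rcoev_c)\co a\otimes b\to c.
$$
Closing up the strand $c$ shows that $\check\varphi\,v=(\varphi\hat v)\,\id_c$. Hence the matrix coefficients of a component of $F$ are the scalars by which the morphisms
$$
\check\varphi_2\,(\id\otimes\check\varphi_1)(v_1\otimes\id)\,v_2
$$
act on their source $e\in I$. Such a scalar is $d_e^{-1}$ times the closure of the morphism. By Lemma~\ref{lem-kirby}, it is a fixed element of $\oo$ times the value of a fixed diagram, made of cups, caps, the coupons $\hat v_1,\hat v_2$ which have no input, and the coupons $\varphi_1,\varphi_2$ which have no output. By naturality of $\tau$, we may pull the first two coupons to the bottom and the last two to the top, without rotating them. What remains between them is a tangle, as claimed. The same argument applies to $F^{-1}$, and to $R^{\pm1}$ with the morphisms $\check\varphi\,\tau^{\pm1}v$.

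Next, $\langle t\rangle\otimes\langle t'\rangle=\langle t\otimes t'\rangle$. If $P$ permutes the factors $H(w_i')$, then $P\langle t\rangle=\langle\beta t\rangle$ for any braiding $\beta$ of the words $w_i'$ which induces $P$, again by naturality. So each contraction of $T$ is the trace of $\langle t\rangle$, for some integral endomorphism $t$ of a word $w=w_1\otimes\cdots\otimes w_m$. For $v\co\un\to w$ and $\varphi\co w\to\un$, naturality gives
$$
\lev_w\,\tau_{w,w^*}\,(v\varphi\otimes\id_{w^*})\,\lcoev_w=\varphi v .
$$
Summing over dual bases, we obtain
$$
\mathrm{Tr}\langle t\rangle=\lev_w\,\tau_{w,w^*}\bigl(t\,(\Pi_{w_1}\otimes\cdots\otimes\Pi_{w_m})\otimes\id_{w^*}\bigr)\lcoev_w .
$$
This lies in $\oo$, by Lemma~\ref{lem-kirby} and \eqref{eq-closed}.
\end{proof}

\begin{prop}\label{prop-nondeg}
The category $\bb$ has a braided model over $\oo$.
\end{prop}
\begin{proof}
Set $G=\prod\GL(M_{ab}^c)$. By Lemma~\ref{lem-contr} and Proposition~\ref{prop-tensors}, the closure of $G\cdot T$ has a point with coordinates in $\oo$. In view of Lemma~\ref{lem-coord}, it suffices to show that this orbit is closed.

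Let $y$ be a point of the closure. It satisfies the pentagon and hexagon equations, and the equations saying that its components $F^{-1}$ and $R^{-1}$ are inverse to $F$ and $R$. The functions $\xi_a$ are $G$-invariant, so they do not vanish at $y$. By Section~\ref{sec-coord}, $y$ defines a fusion category $\bb_y$. The families of scalars $(\lambda_a\lambda_b\lambda_c^{-1})$, for $\lambda\in(K^\times)^I$, form a torus $G_0\subset G$ which fixes $y$. An element of the stabilizer of $y$ is a tensor structure on the identity functor of $\bb_y$, and two elements give isomorphic tensor functors exactly when they agree modulo $G_0$. By Ocneanu rigidity \cite[Theorem 2.31]{ENO}, there are finitely many isomorphism classes of tensor functors $\bb_y\to\bb_y$. So the orbit of $y$ has dimension $\dim G-\dim G_0$, whatever $y$ is. Since the boundary of an orbit consists of orbits of smaller dimension, the boundary of $G\cdot T$ is empty.
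\end{proof}

\subsection{Orders in algebras}\label{sec-orders}
Let $\aaa$ be a fusion category over $\oo$, of any dimension. Let $(A,m,u)$ be an algebra in $\aaa_K$ such that $\Hom(\un,A)=Ku$ and the category of right $A$-modules is semisimple. A \emph{lattice} in $A$ is a choice, for each $a\in I$, of the $\oo$-span of a basis of $\Hom(a,A)$. It defines an object $\Lambda$ of $\aaa$ with $\Lambda_K=A$. An \emph{order} is a lattice for which $m$ and $u$ are morphisms of $\aaa$. An order $\Lambda$ reduces to an algebra $\Lambda_k$ in $\aaa_k$.

\begin{lem}\label{lem-order}
There is an order $\Lambda$ such that the category of right $\Lambda_k$-modules in $\aaa_k$ is semisimple.
\end{lem}
\begin{proof}
Write $A=\un\oplus A'$, with $u$ the inclusion of $\un$ and $\varepsilon\co A\to\un$ the projection. If $\Lambda'$ is a lattice in $A'$ and $t\in K^\times$ is small enough, then $\Lambda_0=\un\oplus t\Lambda'$ is an order.

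Firstly, the orders containing $\Lambda_0$ are uniformly bounded. The right module $A$ is simple, since its endomorphism ring is $K$. The pairing $\varepsilon m$ defines a non-zero morphism of right modules from $A$ to its dual, which is therefore injective. So the pairing is non-degenerate. For any order $\Lambda$, the subring $\Hom(\un,\Lambda)$ of $K$ is a finitely generated $\oo$-module, so it is $\oo$. Hence $\varepsilon m$ is integral on $\Lambda\otimes\Lambda$. If $\Lambda\supset\Lambda_0$, then $\Lambda$ is contained in the dual lattice of $\Lambda_0$. Thus there is a non-zero $\varpi\in\oo$ such that $\varpi\Lambda\subset\Lambda_0$ for all such $\Lambda$.

Secondly, one of these orders is maximal. Consider the triples $(h,h',m')$, with $h,h'\in\End_\aaa(\Lambda_0)$ and $m'\in\Hom_\aaa(\Lambda_0\otimes\Lambda_0,\Lambda_0)$, such that
$$
hh'=\varpi\,\id\qquad\text{and}\qquad m'(h\otimes h)=hm .
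$$
The orders containing $\Lambda_0$ are exactly the lattices $h^{-1}\Lambda_0$ obtained from such triples. The triples are the solutions, in a closed unit polydisc, of polynomial equations with coefficients in a local field. Let $\det h'$ be the determinant of $h'$ on $\bigoplus_a\Hom(a,A)$. By the maximum modulus principle for affinoid algebras \cite[6.2.1, Proposition 4]{BGR}, $|\det h'|$ attains its supremum. The corresponding order $\Lambda=\varpi^{-1}h'\Lambda_0$ is maximal for inclusion.

Thirdly, $\Lambda_k$ has no non-zero nilpotent two-sided ideal. Otherwise it has a non-zero ideal of square zero. Write $\Lambda=J\oplus J'$ in $\aaa$, with $J_k$ this ideal. The components
$$
J\otimes J\to\Lambda,\qquad J\otimes J'\to J',\qquad J'\otimes J\to J'
$$
of $m$ vanish modulo $\mx$. They have finitely many coefficients, and $K$ is algebraically closed, so they are all divisible by $t^2$ for some non-zero $t\in\mx$. Then $t^{-1}J\oplus J'$ is an order strictly containing $\Lambda$, a contradiction.

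By \cite[Theorem 7.1]{CSZ}, an algebra in a finite tensor category with no non-zero nilpotent ideal is exact: the tensor product of a projective object with any module is a projective module. Since $\un$ is projective in $\aaa_k$, all right $\Lambda_k$-modules are projective.
\end{proof}

Fix such an order. Let $\mm(\Lambda)$ be the idempotent completion of the category of free right $\Lambda$-modules $X\otimes\Lambda$, with $X$ in $\aaa$. It is a left module category over $\aaa$.

\begin{lem}\label{lem-split}
The category $\mm(\Lambda)$ is split over $\oo$, and $\mm(\Lambda)_K$ is equivalent to the category of right $A$-modules.
\end{lem}
\begin{proof}
Set $X=\bigoplus_{a\in I}a$, and let $B$ be the endomorphism algebra of the module $X\otimes\Lambda$. Then $\mm(\Lambda)$ is equivalent to the category of finitely generated projective right $B$-modules. As $B=\Hom_\aaa(X,X\otimes\Lambda)$, it is free of finite rank over $\oo$, and its formation commutes with extension of scalars. By Lemma~\ref{lem-order}, $B\otimes k$ is a product of matrix algebras.

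The ring $\oo$ is henselian, so a complete family of orthogonal primitive idempotents of $B\otimes k$ lifts to a family $(e_i)$ in $B$. Each $e_iBe_j$ is free, of rank one if $i$ and $j$ belong to the same block and zero otherwise. Within a block, products of generators are generators, since this holds modulo $\mx$. So $B$ is a product of matrix algebras over $\oo$, and $\mm(\Lambda)$ is split. The second assertion follows, because $X\otimes A$ generates the semisimple category of right $A$-modules and has endomorphism algebra $B\otimes K$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm-main}}\label{sec-proof-main}
By Section~\ref{sec-center}(a) and Proposition~\ref{prop-nondeg}, the center $\zz(\cc)$ has a braided model $\aaa$ over $\oo$. Let $A$ be the algebra of Section~\ref{sec-center}(b), and let $\Lambda$ be an order in $A$ given by Lemma~\ref{lem-order}. It is commutative, since $A$ is. So the free $\Lambda$-modules form a monoidal category, with product
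$$
(X\otimes\Lambda)\otimes_\Lambda(Y\otimes\Lambda)=X\otimes Y\otimes\Lambda,
$$
and this structure extends to $\mm(\Lambda)$. The functor $X\mapsto X\otimes\Lambda$ is monoidal, so free modules have duals, and so do their retracts. The unit object $\Lambda$ is scalar. By Lemma~\ref{lem-split}, $\mm(\Lambda)$ is a fusion category over $\oo$, and $\mm(\Lambda)_K$ is the monoidal category of right $A$-modules in $\zz(\cc)$. Hence $\mm(\Lambda)$ is a model of $\cc$.

If $\cc$ is braided, it is a full braided subcategory of $\zz(\cc)$. The direct sums of the corresponding scalar objects of $\aaa$ then form a braided model of $\cc$. \qed

\subsection{Proof of Theorem~\ref*{thm-functors}}\label{sec-proof-functors}
Let $\Phi\co\cc_K\to\dd_K$ be a tensor functor. Let $\aaa=\cc\boxtimes\dd^{\mathrm{rev}}$ be the external product over $\oo$ of $\cc$ and of $\dd$ with its tensor product reversed. The formula $(X\boxtimes Y)\cdot Z=\Phi(X)\otimes Z\otimes Y$ makes $\dd_K$ a semisimple module category over $\aaa_K$, generated by the simple object $\un$. By Ostrik's theorem \cite{Os}, it is equivalent to the category of right modules over the internal endomorphism algebra $A$ of $\un$, in such a way that $\un$ corresponds to $A$. We have $\Hom(\un,A)=K$, so Section~\ref{sec-orders} provides a split $\aaa$-module category $\mm(\Lambda)$ with $\mm(\Lambda)_K\simeq\dd_K$.

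Consider the functor of right $\dd$-module categories
$$
\dd\to\mm(\Lambda),\qquad Y\mapsto(\un\boxtimes Y)\otimes\Lambda .
$$
It becomes an equivalence over $K$. An $\oo$-linear functor between split categories with this property induces a bijection on the isomorphism classes of scalar objects, and so is an equivalence. Thus $\cc$ acts on $\dd$ by endofunctors of right $\dd$-module categories. These endofunctors form a monoidal category equivalent to $\dd$, by evaluation at $\un$. We get a tensor functor $\cc\to\dd$, whose extension to $K$ is isomorphic to $\Phi$. If $\Phi$ is an equivalence, then so is this functor, by the remark just made. \qed

\subsection{Proof of the corollaries}\label{sec-proof-cor}
We first record how to pass from local to global lattices.

\begin{lem}\label{lem-patch}
Let $T$ be a finite family of tensors on finite dimensional $\overline\QQ$-vector spaces $M_i$, and let $\nu$ be a non-zero algebraic integer. Assume that, for every $p$ and every embedding $\overline\QQ\to K$ sending $\nu$ to a unit, the spaces $M_i\otimes K$ have bases in which $T$ has entries in $\oo$. Then the $M_i$ have bases in which $T$ has entries in $\oo_E[1/\nu]$, for some number field $E$.
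\end{lem}
\begin{proof}
Choose any bases, and a number field $E_0$ containing $\nu$ and the entries of $T$. Let $\Sigma$ be the finite set of primes of $E_0$ which do not divide $\nu$ and at which some entry is not integral. For $\mathfrak p\in\Sigma$, suitable bases exist over a finite extension $L_{\mathfrak p}$ of the completion of $E_0$. By Krasner's lemma, there is a finite Galois extension $E/E_0$ whose completions above each $\mathfrak p\in\Sigma$ contain a copy of $L_{\mathfrak p}$. Take the lattices spanned by the suitable bases at the primes of $E$ above $\Sigma$, and those spanned by the initial bases at the other primes not dividing $\nu$. These are the completions of finitely generated projective $\oo_E[1/\nu]$-modules on which $T$ is defined. The modules become free after a finite extension of $E$, since every ideal becomes principal in such an extension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-global}]
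By Ocneanu rigidity, a (braided) fusion category over $\CC$ is defined over $\overline\QQ$, see \cite[Section 2]{ENO}. By Theorem~\ref{thm-main}, Lemma~\ref{lem-patch} applies to $F^{\pm1}$ (and $R^{\pm1}$) with $\nu=\dim(\cc)$. We conclude by Lemma~\ref{lem-coord}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-lift}]
Reduction is well defined by Theorems~\ref{thm-main} and~\ref{thm-functors}, and it is compatible with dimensions. We recall two facts from \cite[Theorem 9.3 and its proof]{ENO}. A fusion category over $k$ of non-zero dimension lifts to the ring $W(k)$ of Witt vectors. Moreover, its deformation cohomology vanishes, so that any two lifts to a complete discrete valuation ring with residue field $k$ are equivalent. Also, by Ocneanu rigidity, equivalence classes of fusion categories do not change under extensions of algebraically closed fields of characteristic zero. This is how a lift is regarded as a category over $K$.

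Let $\cc$ be a fusion category over $\oo$ of invertible dimension. It is defined over $\oo_E$ for some local field $E$. Let $\kk\supset W(k)$ be the ring of integers of the completion of the maximal unramified extension of $E$. Over $\kk$, both $\cc$ and the lift of $\cc_k$ to $W(k)$ are lifts of $\cc_k$, so they are equivalent. Thus reduction followed by lifting is the identity. Since lifting is injective \cite{Et}, this proves (a).

Conjugating a model by an element of the inertia group does not change its reduction. So (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hopf}]
Let $H$ be a semisimple Hopf algebra of dimension $n$ over $K$, with $p\nmid n$. Its antipode is an involution by the Larson--Radford theorem, so its category of modules has dimension $n$. By Theorem~\ref{thm-main}, this category has a model $\cc$ over $\oo$. By Theorem~\ref{thm-functors}, the forgetful functor comes from a tensor functor $\Phi$ from $\cc$ to free $\oo$-modules of finite rank. Tannaka reconstruction makes
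$$
H'=\End(\Phi)=\prod_{a\in I}\End_\oo(\Phi(a))
$$
a Hopf algebra over $\oo$, free of rank $n$, with $H'\otimes K\cong H$. Complex semisimple Hopf algebras are defined over $\overline\QQ$ by \cite{St}. So (a) follows from Lemma~\ref{lem-patch}, applied to the five structure maps with $\nu=n$.

The Hopf algebra $H'\otimes k$ is involutory and its dimension is non-zero in $k$, so it is semisimple and cosemisimple \cite[Corollary 3.2]{EG1}. Its bialgebra cohomology vanishes \cite{St}. As in the proof of \cite[Theorem 2.1]{EG1}, it therefore has a unique lift to any complete discrete valuation ring with residue field $k$. The argument given for Corollary~\ref{cor-lift} now shows that $H$ is the lift of $H'\otimes k$. So lifting is surjective. It is injective by \cite{Et}, which proves (b).
\end{proof}

\begin{thebibliography}{DMNO}

\bibitem[BGR]{BGR} Bosch, S., G\"untzer, U., Remmert, R., \emph{Non-Archimedean analysis}, Springer-Verlag, Berlin, 1984.

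\bibitem[BDDM]{BDDM} Brotbek, D., Daskalopoulos, G., Deng, Y., Mese, C., \emph{Pluriharmonic maps into Euclidean buildings and symmetric differentials}, arXiv:2206.11835.

\bibitem[BN]{BN} Brugui\`eres, A., Natale, S., \emph{Exact sequences of tensor categories}, Int. Math. Res. Not. (2011), 5644--5705.

\bibitem[BV]{BV} Brugui\`eres, A., Virelizier, A., \emph{On the center of fusion categories}, Pacific J. Math. 264 (2013), 1--30.

\bibitem[CSZ]{CSZ} Coulembier, K., Stroi\'nski, M., Zorman, T., \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[CM]{CM} Cuadra, J., Meir, E., \emph{On the existence of orders in semisimple Hopf algebras}, Trans. Amer. Math. Soc. 368 (2016), 2547--2562.

\bibitem[DMNO]{DMNO} Davydov, A., M\"uger, M., Nikshych, D., Ostrik, V., \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013), 135--177.

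\bibitem[DP]{DP} De Concini, C., Procesi, C., \emph{A characteristic free approach to invariant theory}, Adv. Math. 21 (1976), 330--354.

\bibitem[DM]{DM} Deng, Y., Mese, C., \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.

\bibitem[Et]{Et} Etingof, P., \emph{On faithfulness of the lifting for Hopf algebras and fusion categories}, Algebra Number Theory 12 (2018), 551--569.

\bibitem[EG1]{EG1} Etingof, P., Gelaki, S., \emph{On finite-dimensional semisimple and cosemisimple Hopf algebras in positive characteristic}, Int. Math. Res. Not. (1998), 851--864.

\bibitem[EG2]{EG2} Etingof, P., Gelaki, S., \emph{Reductions of tensor categories modulo primes}, Comm. Algebra 39 (2011), 4634--4643.

\bibitem[EGNO]{EGNO} Etingof, P., Gelaki, S., Nikshych, D., Ostrik, V., \emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

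\bibitem[ENO]{ENO} Etingof, P., Nikshych, D., Ostrik, V., \emph{On fusion categories}, Ann. of Math. (2) 162 (2005), 581--642.

\bibitem[Ey]{Ey} Eyssidieux, P., \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004), 503--564.

\bibitem[GSY]{GSY} Gannon, T., Schopieray, A., Yadav, H., \emph{On Haagerup-Izumi fusion categories}, arXiv:2609.25185.

\bibitem[GM]{GM} Gilmer, P., Masbaum, G., \emph{Integral lattices in TQFT}, Ann. Sci. \'Ecole Norm. Sup. (4) 40 (2007), 815--844.

\bibitem[Go1]{Go1} Godfard, P., \emph{Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem[Go2]{Go2} Godfard, P., \emph{Semisimplicity of conformal blocks}, arXiv:2507.06318.

\bibitem[GS]{GS} Gromov, M., Schoen, R., \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

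\bibitem[HT]{HT} Hagge, T., Titsworth, M., \emph{Geometric invariants for fusion categories}, arXiv:1509.03275.

\bibitem[Ka]{Ka} Katzarkov, L., \emph{On the Shafarevich maps}, in Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997, 173--216.

\bibitem[Kl]{Kl} Klingler, B., \emph{Symmetric differentials, K\"ahler groups and ball quotients}, Invent. Math. 192 (2013), 257--286.

\bibitem[La]{La} Landvogt, E., \emph{Some functorial properties of the Bruhat-Tits building}, J. Reine Angew. Math. 518 (2000), 213--241.

\bibitem[MW]{MW} Masbaum, G., Wenzl, H., \emph{Integral modular categories and integrality of quantum invariants at roots of unity of prime order}, J. Reine Angew. Math. 505 (1998), 209--235.

\bibitem[Me]{Me} Meir, E., \emph{Semisimple Hopf algebras via geometric invariant theory}, Adv. Math. 311 (2017), 61--90.

\bibitem[M\"u1]{Mu1} M\"uger, M., \emph{From subfactors to categories and topology. II. The quantum double of tensor categories and subfactors}, J. Pure Appl. Algebra 180 (2003), 159--219.

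\bibitem[M\"u2]{Mu2} M\"uger, M., \emph{On the structure of modular categories}, Proc. London Math. Soc. (3) 87 (2003), 291--308.

\bibitem[Os]{Os} Ostrik, V., \emph{Module categories, weak Hopf algebras and modular invariants}, Transform. Groups 8 (2003), 177--206.

\bibitem[Ro]{Ro} Roberts, J., \emph{Skein theory and Turaev-Viro invariants}, Topology 34 (1995), 771--787.

\bibitem[Si]{Si} Simpson, C., \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[St]{St} \c{S}tefan, D., \emph{The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite}, J. Algebra 193 (1997), 571--580.

\end{thebibliography}
\end{document}
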